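\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[left=2cm,right=2cm,bottom=3cm,top=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{A converse to Haar's theorem for definable quotient groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 54H05, 22D05; Secondary 28C10, 37A20, 20N05}
\keywords{Definable group, group with a Polish cover, Haar measure, Ulam stability, group configuration, local group, countable Borel equivalence relation}

\begin{abstract}
Groups with a Polish cover are defined by means of a presentation. We show that in the presence of a measure the presentation can be recovered from the group law. Suppose that the quotient of a standard Borel space by a countable Borel equivalence relation carries a Borel group law whose translations preserve a measure class. We prove that this group has a Polish cover, and that it has a subgroup of countable index of the form $G/\Gamma$ with $G$ locally compact and $\Gamma$ countable. When the relation is equality, this is the converse to Haar's theorem due to Weil and Mackey. It follows that the relation is hyperfinite, and that the only uncountable fields of this kind are the local fields. The main step is a group configuration theorem for probability spaces. It implies that a measurable quasigroup which is associative with positive probability agrees exactly, on a set of positive measure and after relabelling, with a locally compact group.
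\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many groups that serve as invariants are quotients of a topological group by a subgroup which is not closed. For instance, if $\Lambda$ is a torsion-free abelian group of rank $d$ without free summands, then $\mathrm{Ext}(\Lambda,\mathbb Z)$ is the quotient of a profinite completion of $\mathbb Z^d$ by the dense subgroup $\mathbb Z^d$. Its quotient topology is trivial. Bergfalk, Lupini and Panagiotopoulos \cite{BLP1} regard such an object as a \emph{group with a Polish cover}: a quotient $G/N$ of a Polish group by a Polishable normal subgroup, the morphisms being the homomorphisms with Borel lifts. They prove that in this category $\mathrm{Ext}(\Lambda,\mathbb Z)$ determines $\Lambda$.

The morphisms of this category refer only to Borel structure, while its objects come with a topological group. The corresponding intrinsic notion is that of a \emph{definable group} \cite{BLP2}, which is a quotient $X/E$ by a suitable Borel equivalence relation together with a Borel group law. Here $X$ has no algebraic structure, and a lift of the multiplication to $X$ is associative only modulo $E$. This raises a basic question. Which definable groups have a cover, and can the cover be found from the group law? We answer it for countable $E$ in the presence of a measure.

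\subsection{Definable groups with a Haar measure}

A \emph{definable group of countable type} is a group $\mathcal G$ whose underlying set is $X/E$, where $E$ is a countable Borel equivalence relation on a standard Borel space $X$, and for which
\[\{(a,b,c)\in X^3: [a][b]=[c]\}\]
is Borel. Given a Borel probability measure $\mu$ on $X$, we call a subset of $\mathcal G$ Borel, or null, if its preimage in $X$ is. We say that $\mathcal G$ is \emph{measured} if $\mu$ can be chosen so that all left translates of null Borel sets are null. If $G$ is a locally compact Polish group and $\Gamma$ is a countable normal subgroup, then Haar measure shows that $G/\Gamma$ is measured. Examples are $\mathbb R/\mathbb Q$, $\mathcal P(\omega)/\mathrm{Fin}$, and the groups $\mathrm{Ext}(\Lambda,\mathbb Z)$ above. Our main result is a converse.

\begin{theorem}\label{T:main}
A definable group $\mathcal G$ of countable type is measured if and only if it has a Borel subgroup of countable index which is definably isomorphic to $G/\Gamma$, for some locally compact Polish group $G$ and some countable normal subgroup $\Gamma$. In this case:
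\begin{enumerate}
\item $G$ is determined by $\mathcal G$ up to local isomorphism;
\item $\mathcal G$ itself is definably isomorphic to a group with a Polish cover;
\item if $\mathcal G$ is abelian, then one may take the subgroup to be all of $\mathcal G$, and $G$ to be abelian.
\end{enumerate}
\end{theorem}

Passing to a subgroup is necessary in general; see Example \ref{E:index}. The theorem also applies to quotients by Borel actions of locally compact Polish groups, since these have countable Borel cross sections \cite{KecSec}. It puts strong restrictions on both $E$ and the algebra that $X/E$ can carry.

\begin{corollary}\label{C:main}
Let $\mathcal G=X/E$ be a measured definable group of countable type.
\begin{enumerate}
\item $E$ is hyperfinite, and it preserves a $\sigma$-finite measure with the same $E$-invariant null sets as $\mu$.
\item If $\mathcal G$ is the additive group of a ring without zero divisors whose multiplication has a Borel lift, then this ring is definably isomorphic to a locally compact Polish ring. If it is an uncountable field, then it is a local field.
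\end{enumerate}
\end{corollary}

For example, the base-free isomorphism relation for extensions of $\mathbb Z[1/p]^d$ by $\mathbb Z$ is not treeable when $d\geq2$ \cite{BLP1}. So its quotient carries no measured group law at all, whereas the base-preserving relation has quotient $\mathrm{Ext}(\mathbb Z[1/p]^d,\mathbb Z)$. The measure is essential here: for any countable Borel $E$, the finite subsets of $X/E$ form a definable group of countable type under symmetric difference.

\subsection{Ulam stability for the associative law}

The Ulam stability theorems of Kanovei and Reeken \cite{KR} and of \cite{BLP1} begin with two topological groups and correct an approximate homomorphism between them. In Theorem \ref{T:main} no group is given, and what must be corrected is an approximate group law. We do this under a much weaker hypothesis than associativity modulo $E$.

All random variables take values in standard Borel spaces. A tuple of them is \emph{quasi-independent} if its law is absolutely continuous with respect to the product of its marginals. A triple is a \emph{line} if its entries are pairwise quasi-independent and it lies almost surely in a Borel set within which any two coordinates leave only countably many possibilities for the third.

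\begin{definition}
A \emph{group configuration} is a tuple of random variables $(x,y,z,p,q,w)$ such that $(x,y,z)$ is quasi-independent and
\[(x,y,p),\qquad (y,z,q),\qquad (p,z,w),\qquad (x,q,w)\]
are lines. It is \emph{standard} if there is a locally compact Polish group $G$, and there are six Borel injections into $G$, each defined on a set of full measure and turning one of the variables $v$ into a $G$-valued variable $\hat v$, such that the law of $(\hat x,\hat y,\hat z)$ is absolutely continuous with respect to Haar measure on $G^3$ and almost surely
\[\hat p=\hat x\hat y,\qquad \hat q=\hat y\hat z,\qquad \hat w=\hat x\hat y\hat z.\]
\end{definition}

\begin{theorem}\label{T:config}
For every group configuration, the underlying probability space has a countable partition, modulo a null set, into events conditional on each of which the configuration is standard.
\end{theorem}

\begin{corollary}\label{C:assoc}
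Let $(X,\mu)$ be a standard probability space, and let $*$ be a Borel binary operation on $X$. Suppose that all the maps $b\mapsto a*b$ and $b\mapsto b*a$ are countable-to-one and pull null sets back to null sets. If $(a*b)*c=a*(b*c)$ on a non-null set of triples, then there are a locally compact Polish group $G$ and partial Borel injections $\alpha,\beta,\gamma$ from $X$ to $G$ such that $\gamma(a*b)=\alpha(a)\beta(b)$ on a non-null set of pairs.
\end{corollary}

\subsection{Earlier work}

When $E$ is equality, Theorem \ref{T:main} amounts to Mackey's theorem that a standard Borel group with an invariant measure class is locally compact \cite[Theorem 7.1]{Mac}, which builds on Weil \cite[Appendix I]{Weil}. That argument obtains a topology from the regular representation. For ergodic $E$ it has no starting point, since every measurable function on $X/E$ is almost everywhere constant.

A smooth counterpart of Theorem \ref{T:main} is the theorem of Trentinaglia and Zhu that connected \'etale stacky Lie groups are presented by crossed modules \cite{TZ}. Lupini has characterized categories of groups with a Polish cover by universal properties \cite{Lup1,Lup2}; those results take Polish groups as given. Frisch and Shinko \cite{FS} proved that the coset relation of a countable normal subgroup of a Polish group is hyperfinite, and we use this in Corollary \ref{C:main}.

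The six-point configuration is the one in Hrushovski's group configuration theorem for stable theories \cite[Chapter 5]{Pil}. We replace independence by quasi-independence, and finite ambiguity by countable ambiguity. The finite analogue of Corollary \ref{C:assoc} was studied by Gowers and Long \cite{GL}, who obtain approximate agreement with a metric group. Green \cite{Gre} showed that exact agreement with a group can fail in that setting. We get exact agreement because a measurable set is nearly full in some box, a fact with no uniform finite version. Accordingly, we obtain no quantitative bounds.

Our majority arguments are in the tradition of \cite{BLR,KR}. The passage from a local group to a group is a theorem of van den Dries and Goldbring \cite{DG}, which rests on Goldbring's solution of Hilbert's fifth problem for local groups \cite{Gol}. That passage fails for Polish local groups \cite{EK}. We do not treat the Baire category analogue of Theorem \ref{T:main}, nor quotients by actions of general Polish groups.

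\subsection{The structure of the paper}

Section \ref{S:prelim} collects preliminaries. Section \ref{S:latin} is the core of the argument. There we represent approximate symmetries of a Latin square by couplings, and show that two of them are either almost equal or almost disjoint. This gap turns a compact space of couplings into an exact local group. In Section \ref{S:config} we prove Theorem \ref{T:config}, in Section \ref{S:covers} we prove Theorem \ref{T:main}, and in Section \ref{S:appl} we prove Corollary \ref{C:main}.

\section{Preliminaries}\label{S:prelim}

\subsection{Borel sets and measures}

Our reference is \cite{Kec}. By the Lusin--Novikov theorem, a Borel set with countable sections is a countable union of graphs of partial Borel functions. Analytic sets are universally measurable, and a partial function with analytic graph is Borel on every Borel subset of its domain. Every countable Borel equivalence relation is the orbit relation of a countable group of Borel automorphisms \cite{FM}.

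We use twice the following \emph{box principle}, which follows by approximating a set with finite disjoint unions of boxes. If $B$ is a non-null Borel subset of a finite product of standard $\sigma$-finite measure spaces and $e>0$, then $B$ has relative measure greater than $1-e$ in some Borel box of finite positive measure.

Haar measure means left Haar measure. Its null sets are invariant under inversion and under translations on both sides.

\subsection{Definable groups of countable type}

A map between quotients of standard Borel spaces is \emph{definable} if it has a Borel lift. For countable Borel equivalence relations, Lusin--Novikov shows that this is the same as having Borel graph. In particular, the operations of a definable group of countable type are definable, and so is the inverse of a definable bijection between two such groups. A Polish group is a definable group of countable type with $E$ the equality relation.

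\begin{lemma}\label{L:null}
In a measured definable group of countable type, the collection of null Borel sets does not depend on the witnessing measure. It is invariant under inversion and right translations.
\end{lemma}

\begin{proof}
Let $\mu,\mu'$ be witnessing measures and let $B\subseteq\mathcal G$ be Borel. The sections of $\{(a,b):[a]^{-1}[b]\in B\}$ are the preimages of $[a]B$ and $[b]B^{-1}$. By Fubini's theorem for $\mu'\times\mu$, the set $B$ is $\mu$-null if and only if $B^{-1}$ is $\mu'$-null. All the assertions follow.
\end{proof}

Averaging the translates of $\mu$ under a countable group generating $E$ does not change the $E$-invariant null sets. So we always assume that $E$-saturations of $\mu$-null sets are $\mu$-null.

\subsection{Quasi-independence}

A law which is absolutely continuous with respect to some product measure is absolutely continuous with respect to the product of its own marginals. Hence quasi-independence is preserved by conditioning on an event of positive probability, and by applying Borel functions to the entries separately. A triple $(a,b,c)$ is quasi-independent if and only if the pairs $(b,c)$ and $(a,(b,c))$ are. If $(a,a)$ is quasi-independent, then the law of $a$ is purely atomic.

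Lines and group configurations are therefore preserved by conditioning. Call a line \emph{strict} if its Borel set can be chosen so that any two coordinates determine the third. By three applications of Lusin--Novikov, every line is strict conditional on some event of positive probability.

\subsection{Local groups}

Following \cite{DG}, a \emph{local group} is a Hausdorff space $O$ with an element $1$, a continuous inversion $O\to O$, and a continuous product defined on an open subset of $O^2$, subject to the following axioms. The identities $1u=u1=u$ and $uu^{-1}=u^{-1}u=1$ hold for all $u$. If $uv$ and $vw$ are defined and one of $(uv)w$ and $u(vw)$ is defined, then both are defined and they are equal. A symmetric open neighborhood $V$ of $1$ is again a local group, with $uv$ defined when it lies in $V$. This is called a \emph{restriction} of $O$.

\begin{theorem}[van den Dries--Goldbring {\cite[Theorem 1.1]{DG}}]\label{T:DG}
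Every locally compact local group has a restriction which is also a restriction of a Hausdorff topological group.
\end{theorem}

If the local group is second countable, then the subgroup generated by this restriction is locally compact, $\sigma$-compact and first countable, hence Polish.

\section{Approximate symmetries of a Latin square}\label{S:latin}

Throughout this section $(A,\mu)$ and $(C,\nu)$ are standard probability spaces, $L$ is a standard Borel space, and
\[\ell\colon A\times C\to L\]
is a Borel map which is injective in each variable separately. We give $A$, $C$ and $L$ compact metrizable topologies generating their Borel structures. The model case is $\ell(a,c)=a^{-1}c$ for subsets $A,C$ of a group, where simultaneous left translations preserve $\ell$. We fix the constants
\[\eta=10^{-2},\qquad \varepsilon=10^{-4}.\]

\subsection{Couplings}

A \emph{coupling} of $\mu$ is a Borel probability measure $\sigma$ on $A^2$ with both marginals equal to $\mu$. The couplings form a compact metrizable space in the weak topology. They also form a monoid: $\sigma\sigma'$ is the law of $(a,a'')$, where $a,a',a''$ is the Markov chain with $(a,a')\sim\sigma$ and $(a',a'')\sim\sigma'$. The identity $1$ is the diagonal coupling. Exchanging the coordinates gives an involution $\sigma\mapsto\sigma^*$ which reverses products.

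Let $d(\sigma,\sigma')=\sup_B|\sigma(B)-\sigma'(B)|$ be the total variation distance. It is weakly lower semicontinuous, is preserved by the involution, and is not increased by multiplication on either side. Also, $1-d(\sigma,1)$ is the mass that $\sigma$ gives to the diagonal.

We consider pairs $\theta=(\sigma,\tau)$, where $\sigma$ is a coupling of $\mu$ and $\tau$ is a coupling of $\nu$. Operations on pairs are coordinatewise, and the distance $d$ between pairs is the larger of the two distances. Decorations of $\theta$ are inherited by $\sigma$ and $\tau$. The \emph{defect} of $\theta$ is the probability that
\[\ell(a,c)\neq\ell(a',c'),\]
where $(a,a')\sim\sigma$ and $(c,c')\sim\tau$ are independent. Let $M_t$ be the set of pairs of defect at most $t$. Convergence of pairs always means weak convergence.

\begin{lemma}\label{L:gap}
\leavevmode
\begin{enumerate}
\item $M_t$ is compact, $M_t^*=M_t$, and $M_sM_t\subseteq M_{s+t}$.
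\item If $\theta\in M_t$, then $d(\theta^*\theta,1)\leq2t$ and $d(\theta\theta^*,1)\leq2t$.
\item If $\theta,\theta'\in M_\eta$, then $d(\sigma,\sigma')$ and $d(\tau,\tau')$ are either both at most $4\eta$ or both at least $1-4\eta$.
\item If $\theta_n\to\theta$ and $\theta_n'\to\theta'$ in $M_t$ and $\theta_n\theta_n'\to\theta''$, then $d(\theta'',\theta\theta')\leq2t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The last two assertions are immediate. Let $\theta_n\to\theta$ with $\theta_n\in M_t$, and let $e>0$. By Lusin's theorem, $\ell$ is continuous on a compact set $K$ of measure greater than $1-e$. The set of $(a,a',c,c')$ such that $(a,c),(a',c')\in K$ and $\ell(a,c)=\ell(a',c')$ is closed. It has measure at least $1-t-2e$ for each $\sigma_n\times\tau_n$, and hence for $\sigma\times\tau$. Thus $\theta\in M_t$.

(2) Let $(a,a')$ and $(a,a'')$ have law $\sigma$, with $a',a''$ conditionally independent given $a$. Then $(a',a'')\sim\sigma^*\sigma$. Take an independent $(c,c')\sim\tau$. With probability at least $1-2t$ we have
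\[\ell(a',c')=\ell(a,c)=\ell(a'',c'),\]
and then $a'=a''$. The other three estimates are symmetric.

(3) Let $r$ and $s$ be the masses that $\sigma^*\sigma'$ and $\tau^*\tau'$ give to the diagonals. If exactly one of the equalities $a=a'$ and $c=c'$ holds, then $\ell(a,c)\neq\ell(a',c')$. Since $\theta^*\theta'\in M_{2\eta}$, we get
\[r(1-s)+s(1-r)\leq2\eta.\]
The left side is at least each of $\min(r,1-r)$, $\min(s,1-s)$ and $|r-s|$. So $r,s$ are both at most $2\eta$ or both at least $1-2\eta$. By (2),
\[d(\sigma^*\sigma',1)\leq d(\sigma',\sigma)+2\eta,\qquad
d(\sigma',\sigma)\leq d(\sigma\sigma^*\sigma',\sigma)+2\eta\leq d(\sigma^*\sigma',1)+2\eta.\]
Hence $d(\sigma,\sigma')$ is within $2\eta$ of $1-r$. Likewise $d(\tau,\tau')$ is within $2\eta$ of $1-s$.

(4) Take a limit point of the laws of the Markov chains defining $\sigma_n\sigma_n'$. It is the law of a triple with $(a,a')\sim\sigma$, $(a',a'')\sim\sigma'$ and $(a,a'')\sim\sigma''$. Choose $b$ with $(a',b)\sim\sigma'$, conditionally independent of $(a,a'')$ given $a'$. Then $(a,b)\sim\sigma\sigma'$ and $(a'',b)\sim(\sigma')^*\sigma'$. By (2), $b=a''$ with probability at least $1-2t$. The same argument applies to $\tau$.
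\end{proof}

For $\theta,\theta'\in M_\eta$ write $\theta\approx\theta'$ if $d(\theta,\theta')\leq1/2$, equivalently if $d(\theta,\theta')\leq4\eta$. By Lemma \ref{L:gap}(3) this is an equivalence relation, and it is closed because $d$ is lower semicontinuous. Therefore
\[U:=M_\eta/{\approx}\]
is compact and metrizable. For $t\leq\eta$ let $U_t\subseteq U$ be the image of $M_t$. Put
\[[\theta]^{-1}=[\theta^*],\qquad [\theta][\theta']=[\theta\theta']\quad(\theta\in M_s,\ \theta'\in M_t,\ s+t\leq\eta).\]
Changing representatives moves $\theta\theta'$ by at most $8\eta$, so the product is well defined. By Lemma \ref{L:gap}(4), the map $(\theta,\theta')\mapsto[\theta\theta']$ is continuous. By compactness, so is the product $U_s\times U_t\to U_{s+t}$. Inversion is also continuous. The associative law holds on $U_r\times U_s\times U_t$ when $r+s+t\leq\eta$. By Lemma \ref{L:gap}(2), $uu^{-1}=u^{-1}u=1$ for $u\in U_{\eta/2}$.

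\subsection{The local group}

A translation is determined by its value at one point. The same holds for elements of $U$, in the following sense. For $a,a'\in A$ let
\[\Phi(a,a')=\{(c,c')\in C^2:\ell(a,c)=\ell(a',c')\},\]
which is the graph of a partial Borel injection. We say that $(a,a')$ \emph{anchors} $\theta$ if $\tau(\Phi(a,a'))\geq2/3$.

\begin{lemma}\label{L:anchor}
\leavevmode
\begin{enumerate}
\item If $\theta\in M_t$, then the pairs anchoring $\theta$ have $\sigma$-measure at least $1-3t$.
\item If one pair anchors both $\theta,\theta'\in M_\eta$, then $\theta\approx\theta'$.
\item If $\theta\approx\theta'$, the pair $(a,a')$ anchors $\theta$, and $(a,a'')$ anchors $\theta'$, then $a'=a''$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Markov's inequality. For (2), the restrictions of $\tau$ and $\tau'$ to the graph $\Phi(a,a')$ are both dominated by the lift of $\nu$ to this graph, which has mass at most $1$. Each restriction has mass at least $2/3$, so they have a common part of mass at least $1/3$. Thus $d(\tau,\tau')\leq2/3$, and Lemma \ref{L:gap}(3) applies. For (3), the sets $\Phi(a,a')$ and $\Phi(a,a'')$ both have $\tau$-measure at least $2/3-4\eta>1/2$. A common point $(c,c')$ satisfies $\ell(a',c')=\ell(a'',c')$.
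\end{proof}

We may therefore define a partial map $\kappa\colon A^2\to U$ by setting $\kappa(a,a')=[\theta]$ whenever $(a,a')$ anchors $\theta\in M_\eta$. It has analytic graph, and each $\kappa(a,\cdot)$ is injective. Exchanging the roles of $A$ and $C$ gives a notion of anchoring for pairs $(c,c')$, and a partial map $\kappa'\colon C^2\to U$ with the same properties.

So far nothing prevents $U$ from being a point. The next condition supplies enough symmetries.

\begin{definition}
A Borel family $(\theta_i)_{i\in I}$, indexed by a standard probability space $(I,\lambda)$, is \emph{spread} if
\[\bar\sigma:=\int\sigma_i\,d\lambda(i)\ll\mu^2\qquad\text{and}\qquad\bar\tau:=\int\tau_i\,d\lambda(i)\ll\nu^2.\]
\end{definition}

A spread family remains spread if $\lambda$ is conditioned on a non-null set, or if all its members are multiplied on the right by a fixed pair.

\begin{proposition}\label{P:interior}
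If $M_\varepsilon$ contains a spread family, then $U_{2\varepsilon}$ is a neighborhood of $1$ in $U_{\eta/2}$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $\theta^n\in M_{\eta/2}$ with $[\theta^n]\notin U_{2\varepsilon}$ which converge to some $\theta^\infty\approx1$. The pairs that anchor some member of $M_\varepsilon$ form an analytic set. By Lemma \ref{L:anchor}(1) it contains a Borel set $D$ with $\bar\sigma(D)\geq1-3\varepsilon$. If $k$ is the density of $\bar\sigma$, then
\[(\bar\sigma\sigma^n)(D)=\int\left(\int k(a,a')\,1_D(a,a'')\,d\sigma^n(a',a'')\right)d\mu(a).\]
For almost every $a$, the inner integral is at most $1$ and has the form $\int f(a')g(a'')\,d\sigma^n$ with $f\in L^1(\mu)$ and $g$ bounded. Since the marginals of $\sigma^n$ are fixed, approximation by continuous functions shows that it converges to the corresponding integral for $\sigma^\infty$. Hence
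\[(\bar\sigma\sigma^n)(D)\longrightarrow(\bar\sigma\sigma^\infty)(D)\geq1-3\varepsilon-4\eta>0.9.\]
So $(\sigma_i\sigma^n)(D)>0.9$ for some $n$ and $i$. By Lemma \ref{L:anchor}(1), some pair in $D$ anchors $\theta_i\theta^n\in M_\eta$. By Lemma \ref{L:anchor}(2), $u:=[\theta_i][\theta^n]$ lies in $U_\varepsilon$. Then $[\theta^n]=[\theta_i]^{-1}u\in U_{2\varepsilon}$, a contradiction.
\end{proof}

\subsection{Coordinates}

\begin{proposition}\label{P:coord}
Suppose that $M_\varepsilon$ contains a spread family, and let $D\subseteq A\times C$ be a Borel set of measure at least $1/2$. Then there are a locally compact Polish group $G$, a non-null Borel set $F\subseteq D$, and partial Borel injections $\alpha,\beta,\gamma$ from $A,L,C$ to $G$ such that
\[\gamma(c)=\alpha(a)\,\beta(\ell(a,c))\qquad\text{for }(a,c)\in F.\]
Moreover, the images of $(\mu\times\nu)|_F$ under $(a,c)\mapsto\alpha(a)$ and $(a,c)\mapsto\beta(\ell(a,c))$ are absolutely continuous with respect to Haar measure.
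\end{proposition}

\begin{proof}
Let $O$ be the interior of $U_{2\varepsilon}$ in $U_{\eta/2}$. It is symmetric, locally compact and second countable, and it contains $1$ by Proposition \ref{P:interior}. With $uv$ declared defined when it lies in $O$, it is a local group. By Theorem \ref{T:DG}, some restriction $V$ of $O$ is a restriction of a locally compact Polish group $G$. Choose a symmetric open neighborhood $W\subseteq V$ of $1$ with $WW\subseteq V$.

Let $(\theta_i)$ be the spread family. Choose $i_0$ with $[\theta_{i_0}]$ in the support of the law of $[\theta_i]$. By continuity, $[\theta_i][\theta_{i_0}]^{-1}\in W$ for a non-null set of $i$. Restrict to this set and replace $\theta_i$ by $\theta_i\theta_{i_0}^*$. We now have a spread family in $M_{2\varepsilon}$ with $u_i:=[\theta_i]\in W$ for all $i$.

We claim that $\lambda\{i:u_i\in N\}\leq12\varepsilon$ for every Haar null Borel set $N\subseteq W$. Let $\rho$ be the image under $\kappa$ of the restriction of $\mu^2$ to $\kappa^{-1}(V)$. This is a finite measure on $G$. By Fubini's theorem, $\rho(Nv)=0$ for Haar almost every $v$. Fix such a $v\in W$, say $v=[\theta]$ with $\theta\in M_{2\varepsilon}$. Choose $i\sim\lambda$ and then $(a,a')\sim\sigma_i\sigma$. With probability at least $1-12\varepsilon$ we have $\kappa(a,a')=u_iv$. On the other hand, $(a,a')$ has law $\bar\sigma\sigma\ll\mu^2$, so the event $\kappa(a,a')\in Nv$ has probability zero. This proves the claim. By the Lebesgue decomposition, there is a Borel set $I'\subseteq I$ with $\lambda(I')\geq1-12\varepsilon$ on which the law of $u_i$ is absolutely continuous.

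Now choose $i,j\sim\lambda$ independently. Given these, choose $(a_0,a)\sim\sigma_i$ and, independently, a Markov chain $c_0,c_1,c$ with $(c_0,c_1)\sim\tau_j$ and $(c_1,c)\sim\tau_i$. Let $\mathcal E$ be the event that:
\begin{itemize}
\item $i,j\in I'$, $(a,c)\in D$, and $\ell(a_0,c_1)=\ell(a,c)$;
\item the pairs $(a_0,a)$, $(c_0,c_1)$ and $(c_0,c)$ anchor $\theta_i$, $\theta_j$ and $\theta_j\theta_i$, respectively.
\end{itemize}
Since $(a,c)\sim\mu\times\nu$, the complement of $\mathcal E$ has probability at most
\[24\varepsilon+\tfrac12+2\varepsilon+6\varepsilon+6\varepsilon+12\varepsilon<1.\]
The pair $(a_0,c_0)$ has law $\mu\times\nu$ and is independent of $(i,j)$. The law of $(a_0,a,c_0,c)$ is absolutely continuous with respect to $\mu^2\times\nu^2$, because $(a_0,a)$ has law $\bar\sigma\ll\mu^2$ and, given $(i,a_0,a)$, the pair $(c_0,c)$ has law $\bar\tau\tau_i\ll\nu^2$. So we can fix a value of $(a_0,c_0)$ such that, for the conditional probability $P$ given this value, $P(\mathcal E)>0$, the pair $(i,j)$ has law $\lambda^2$, and the law of $(a,c)$ is absolutely continuous with respect to $\mu\times\nu$.

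Define partial maps by
\[\alpha(a)=\kappa(a_0,a),\qquad\gamma(c)=\kappa'(c_0,c),\qquad\beta(\ell(a_0,c))=\gamma(c),\]
keeping only the values that lie in $V$. These maps are injective and have analytic graphs. On $\mathcal E$ we have
\[\alpha(a)=u_i,\qquad\beta(\ell(a,c))=\gamma(c_1)=u_j,\qquad\gamma(c)=u_ju_i.\]
Under $P(\cdot\mid\mathcal E)$ the laws of $u_i$ and $u_j$ are absolutely continuous, since $i,j\in I'$. Restrict the three maps to Borel subsets of their domains carrying the laws of $a$, $\ell(a,c)$ and $c$ under $P(\cdot\mid\mathcal E)$. Let $F$ be the set where the density of $(a,c)$ under $P(\cdot\mid\mathcal E)$ is positive. After removing a null set from $F$ and replacing $G$ by its opposite group, we obtain the proposition.
\end{proof}

\section{Group configurations}\label{S:config}

\begin{proof}[Proof of Theorem \ref{T:config}]
Group configurations are preserved by conditioning. By exhaustion, it suffices to find one event of positive probability conditional on which the configuration is standard. We may therefore condition freely, and we begin by making the four lines strict.

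Let $\mathsf X,\mathsf Y,\mathsf Z,\mathsf P,\mathsf Q,\mathsf W$ be the spaces in which the six variables take values, each equipped with the law of its variable. The Borel sets witnessing strictness are graphs of partial Borel functions, which we write as
\begin{equation}\label{E:lines}
p=f_x(y),\qquad w=g_x(q),\qquad z=\ell(y,q),\qquad z=\ell'(p,w).
\end{equation}
Each of these functions is injective in each of its two variables.

The triple $(x,y,q)$ is quasi-independent, because $(y,q)$ is quasi-independent and is a function of $(y,z)$. For the same reason $(x,p,z)$ is quasi-independent, and hence so is $(x,p,w)$.

Restrict the domains of $f$, $g$ and $\ell$ to the sets where the densities of $(x,y)$, $(x,q)$ and $(y,q)$ are positive. On each of these domains, product measure is now equivalent to the law of the corresponding pair. As $(x,p)$ and $(x,w)$ are quasi-independent, $f_x$ and $g_x$ pull null sets back to null sets for almost every $x$.

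\smallskip
\emph{Step 1: a spread family.} Let $\Omega$ be the set of $(x,y,q)$ for which
\[\ell'(f_x(y),g_x(q))=\ell(y,q),\]
with all terms defined. It carries the law of $(x,y,q)$, so it is non-null for product measure. Put $e=\varepsilon/6$. By the box principle and Fubini's theorem, there are non-null Borel sets $I\subseteq\mathsf X$, $A\subseteq\mathsf Y$ and $C\subseteq\mathsf Q$ such that the section $\Omega_i$ has relative measure greater than $1-e$ in $A\times C$ for every $i\in I$. Let $\mu$ and $\nu$ be the normalized measures on $A$ and $C$. Let $D$ be the part of the domain of $\ell$ inside $A\times C$. Its measure is greater than $1-e$. Extend $\ell|_D$ to $A\times C$ by giving each point outside $D$ a new label of its own. We are now in the setting of Section \ref{S:latin}.

Let $m_i$ and $n_i$ be the images of $\mu$ and $\nu$ under the partial maps $f_i$ and $g_i$. They have mass greater than $1-e$, and for almost every $i$ they belong to the separable spaces $L^1(\mathsf P)$ and $L^1(\mathsf W)$. Shrinking $I$ to a non-null Borel subset, we may assume that this holds for every $i$, and that $\|m_i-m_j\|<e$ and $\|n_i-n_j\|<e$ for all $i,j\in I$. Let $\lambda$ be the normalized measure on $I$, and fix $o\in I$.

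Let $\sigma_i^0$ be the image of $m_i\wedge m_o$ under $p\mapsto(f_i^{-1}(p),f_o^{-1}(p))$. Its mass is greater than $1-2e$, and both its marginals are at most $\mu$. Complete it to a coupling $\sigma_i$ by adding the appropriate multiple of the product of the two remainders of $\mu$. Define $\tau_i^0$ and $\tau_i$ in the same way from $g_i$ and $g_o$, and put $\theta_i=(\sigma_i,\tau_i)$.

Let $(a,a')\sim\sigma_i$ and $(c,c')\sim\tau_i$ be independent. With probability at least $1-6e$ we have $f_i(a)=f_o(a')$, $g_i(c)=g_o(c')$, $(a,c)\in\Omega_i$ and $(a',c')\in\Omega_o$. In that case $\ell(a,c)=\ell(a',c')$. So $\theta_i\in M_\varepsilon$.

We check that the family is spread. The added product terms are absolutely continuous. Let $P_0\subseteq f_o(A)$ be a Borel set on which the measure of $\mathsf P$ is equivalent to $m_o$, and which carries $m_o$. Then $\int\sigma_i^0\,d\lambda$ is dominated by the image of $\lambda\times\mu$ under the partial map
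\[(i,a)\longmapsto(a,f_i(a))\longmapsto(a,f_o^{-1}f_i(a)),\qquad\text{defined when }f_i(a)\in P_0.\]
The first arrow pulls null sets back to null sets because $(y,p)$ is quasi-independent. The second does so by the choice of $P_0$. Hence $\bar\sigma\ll\mu^2$. Quasi-independence of $(q,w)$ gives $\bar\tau\ll\nu^2$ in the same way.

\smallskip
\emph{Step 2: the line $(y,z,q)$.} Apply Proposition \ref{P:coord}. The event $(y,q)\in F$ has positive probability because $F$ is a non-null subset of $D$. Condition on it, and identify $y,z,q$ with their images in $G$ under $\alpha,\beta,\gamma$. Then $q=yz$, and the laws of $y$ and $z$ are absolutely continuous with respect to Haar measure.

\smallskip
\emph{Step 3: the variables $p$ and $w$.} A solution of \eqref{E:lines} is determined by $(x,p,w)$. Let $\Omega'$ be the Borel set of triples $(x,p,w)$ at which the density of the present law of $(x,p,w)$ is positive, and which extend to a solution with $y,z,q\in G$ and $q=yz$. By quasi-independence, almost every value $x_1$ of $x$ has the following properties:
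\begin{itemize}
\item the conditional law of $(p,w)$ given $x=x_1$ is equivalent to product measure on $\Omega'_{x_1}$, and is absolutely continuous with respect to the law of $(p,w)$;
\item the conditional law of $y$ given $x=x_1$ is absolutely continuous with respect to Haar measure.
\end{itemize}
Fix such an $x_1$. The event $(p,w)\in\Omega'_{x_1}$ has positive probability, and we condition on it. Put
\[\hat p=f_{x_1}^{-1}(p)\in G,\qquad\hat w=g_{x_1}^{-1}(w)\in G.\]
The solution determined by $(x_1,p,w)$ has the same third coordinate $z=\ell'(p,w)$ as the one determined by $(x,p,w)$. Hence $\hat w=\hat pz$. By the two properties above, the law of $\hat p$ is absolutely continuous.

\smallskip
\emph{Step 4: the variable $x$.} Put $h=\hat py^{-1}=\hat wq^{-1}$. Given $x$, the pair $(y,q)$ is quasi-independent, and $h$ is a function of $y$ and also a function of $q$. So the conditional law of $h$ given $x$ is purely atomic. Select one atom in a Borel way and condition on the event that $h$ equals it. Now $h$ is a Borel function of $x$.

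It follows that $(x,y)$ is quasi-independent given $h$. But $x$ is a function of $(y,p)$, hence of $(y,h)$. So the conditional law of $x$ given $h$ is purely atomic, and after one more conditioning $x$ is a Borel function of $h$. Thus $\hat x:=h$ is an injective Borel function of $x$ on a set of full measure, and
\[\hat p=\hat xy,\qquad q=yz,\qquad\hat w=\hat xyz.\]
The pair $(\hat p,y)$ is quasi-independent with absolutely continuous marginals, so the law of $\hat x=\hat py^{-1}$ is absolutely continuous. Since $(\hat x,y,z)$ is quasi-independent, its law is absolutely continuous with respect to Haar measure on $G^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:assoc}]
If the law of $(a,b)$ is absolutely continuous with respect to $\mu^2$, then $(a,b,a*b)$ is a line, and the law of $a*b$ is absolutely continuous with respect to $\mu$. Let $x,y,z$ be independent with law $\mu$, and put $p=x*y$, $q=y*z$ and $w=p*z$. Conditional on $w=x*q$, this is a group configuration. Apply Theorem \ref{T:config} and use the identity $\hat q=\hat y\hat z$.
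\end{proof}

\section{Covers of measured definable groups}\label{S:covers}

\subsection{Local homomorphisms}

\begin{lemma}\label{L:vote}
Let $G$ be a locally compact Polish group, let $\mathcal H$ be a definable group of countable type, and let $f_1,f_2,f_3\colon G\to\mathcal H$ be definable maps. Suppose that $f_1(s)f_2(t)=f_3(st)$ on a non-null Borel set $F\subseteq S_0\times G$, where $S_0\subseteq G$ is Borel. Then there are a Borel set $S\subseteq S_0$ of finite positive measure, an open neighborhood $V$ of $1$, and a definable map $\pi\colon V\to\mathcal H$ such that:
\begin{enumerate}
\item for every $g\in V$, the set $S_g=\{s\in S: gs\in S\text{ and }f_1(gs)=\pi(g)f_1(s)\}$ has relative measure at least $0.9$ in $S$;
\item $\pi(gh)=\pi(g)\pi(h)$ whenever $g,h,gh\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the box principle, the set $\{(s,st):(s,t)\in F\}$ meets some box $S\times T\subseteq S_0\times G$ in a set $F'$ of relative measure greater than $0.99$. Translation is continuous on $L^1(G^2)$. So for all $g$ in a neighborhood $V$ of $1$, the set of $(s,u)\in F'$ with $(gs,gu)\in F'$ has relative measure greater than $0.9$. For such a pair,
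\[f_1(gs)f_1(s)^{-1}=f_3(gu)f_3(u)^{-1}.\]
Fixing a suitable $u$, we see that the left side is constant on a set of relative measure at least $0.9$ of points $s\in S$ with $gs\in S$. Let $\pi(g)$ be this constant. It is the unique value that the left side takes on more than half of $S$, so $\pi$ has Borel graph.

For (2), left invariance of Haar measure gives an $s\in S_h\cap S_{gh}$ with $hs\in S_g$. Then $\pi(gh)f_1(s)=f_1(ghs)=\pi(g)\pi(h)f_1(s)$.
\end{proof}

We call a map satisfying (2) a \emph{local homomorphism}. The next proposition is the locally compact form of the Ulam stability theorems in \cite{KR,BLP1}. We need it for uniqueness.

\begin{proposition}\label{P:lift}
Let $G,G'$ be locally compact Polish groups with countable normal subgroups $\Gamma,\Gamma'$. Every definable homomorphism $G/\Gamma\to G'/\Gamma'$ lifts, near $1$, to a continuous local homomorphism from $G$ to $G'$. Any two such lifts agree near $1$.
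\end{proposition}

\begin{proof}
Let $f$ be a Borel lift. For some $\gamma\in\Gamma'$ we have $f(s)f(t)=\gamma f(st)$ on a non-null set. Lemma \ref{L:vote}, with $\mathcal H=G'$, gives a Borel local homomorphism $\pi$, which is a lift by part (1) of that lemma. If $O$ is a neighborhood of $1$ in $G'$, then $\pi$ maps some non-null Borel set $B$ near $1$ into a left translate of $O$. The set $B^{-1}B$ is a neighborhood of $1$ by the Steinhaus--Weil theorem, and $\pi$ maps it into $O^{-1}O$. So $\pi$ is continuous.

If $\pi'$ is another such lift, then $g\mapsto\pi(g)^{-1}\pi'(g)$ is continuous with countable range. By the Baire category theorem it is constant near some $g_0$. Comparing its values at $g_0$ and $vg_0$ gives $\pi(v)=\pi'(v)$ for $v$ near $1$.
\end{proof}

\subsection{The locally compact cover}

\begin{proof}[Proof of the equivalence in Theorem \ref{T:main}]
Suppose that $\mathcal G$ has a subgroup of countable index of the stated form. Transfer a probability measure equivalent to Haar measure to each left coset of this subgroup, and take a weighted sum. The result witnesses that $\mathcal G$ is measured.

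Conversely, let $\mathcal G=X/E$ be measured by $\mu$. Suppose that the law of $(a,b)$ is absolutely continuous with respect to $\mu^2$, and that $c$ is a random variable with $[c]=[a][b]$. Let $N\subseteq X^2$ be a null Borel set. If $(a,c)\in N$, then $[b]\in[a]^{-1}[N_a]$, and this last set is null for almost every $a$. So the law of $(a,c)$ is absolutely continuous with respect to $\mu^2$. By Lemma \ref{L:null}, the same holds for $(b,c)$. Hence $(a,b,c)$ is a line.

Let $m$ be a Borel lift of the multiplication, and let $x,y,z$ be independent with law $\mu$. Put $p=m(x,y)$, $q=m(y,z)$ and $w=m(p,z)$. Then $[w]=[x][q]$, so we have a group configuration. Condition on an event on which it is standard, with group $G_0$. Invert the injections that define $\hat y,\hat z,\hat q$, compose with $X\to\mathcal G$, and extend by the identity element. This gives definable maps $f_1,f_2,f_3\colon G_0\to\mathcal G$ with $f_1(\hat y)f_2(\hat z)=f_3(\hat y\hat z)$ almost surely.

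Choose a Borel set $S_0$, inside the range of the injection defining $\hat y$, which carries the law of $\hat y$ and on which this law is equivalent to Haar measure. Let $j\colon S_0\to X$ be the inverse injection. It lifts $f_1$, and it pulls $\mu$-null sets back to Haar null sets. Apply Lemma \ref{L:vote} to obtain $S$, $V$ and $\pi\colon V\to\mathcal G$.

The set $\pi^{-1}(1)$ is countable. Indeed, fix a countable group of Borel automorphisms generating $E$. If $\pi(g)=1$, then for some $T$ in this group the set
\[\{s\in S: gs\in S\text{ and }j(gs)=Tj(s)\}\]
is non-null. For fixed $T$ these sets are pairwise disjoint as $g$ varies, because $j$ is injective. So only countably many of them are non-null.

Choose a symmetric open neighborhood $V_0$ of $1$ with $V_0^3\subseteq V$. Let $G$ be the subgroup of $G_0\times\mathcal G$ generated by the graph of $\pi|_{V_0}$. Since $\pi$ is a local homomorphism, the graphs of $\pi$ over small neighborhoods of $1$ form a neighborhood base for a group topology on $G$. In this topology the graph of $\pi|_{V_0}$ is open and homeomorphic to $V_0$. Thus $G$ is a locally compact Polish group, covered by countably many translates of that graph. The second projection $G\to\mathcal G$ is therefore a definable homomorphism. Its kernel $\Gamma$ is countable, since $\pi|_{V_0}$ is countable-to-one. By Lusin--Novikov, its image $\mathcal H$ is Borel and is definably isomorphic to $G/\Gamma$.

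By Fubini's theorem there is an $s\in S$ such that $B=\{g\in V_0:s\in S_g\}$ is non-null. Then $\mathcal Hf_1(s)$ contains the classes of all points of $j(Bs)$, and $j(Bs)$ is not $\mu$-null. By Lemma \ref{L:null}, all cosets of $\mathcal H$ are non-null. So there are only countably many of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(1) and (3)]
(1) Suppose that $G/\Gamma$ and $G'/\Gamma'$ represent two Borel subgroups of countable index. The intersection of these subgroups pulls back to Borel subgroups of countable index in $G$ and $G'$. These are open, by the Steinhaus--Weil theorem. Apply Proposition \ref{P:lift} to the resulting definable isomorphism and to its inverse. By uniqueness, the two local lifts are inverse to each other near $1$.

(3) Suppose that $\mathcal G$ is abelian. The commutator map of $G$ is continuous and takes values in $\Gamma$. By the Baire category theorem it is constant on some set $gV\times hV$, with $V$ a neighborhood of $1$. The centralizers of $g$ and $h$ are closed and of countable index, hence open. So we may assume that $V$ centralizes $g$ and $h$. For $v,v'\in V$ we get $[g,h]=[gv,hv']=[g,h][v,v']$. Hence $V$ generates an open abelian subgroup $G_1$, whose image in $\mathcal G$ has countable index. Let $F$ be a countable discrete free abelian group, and map its basis onto a set of coset representatives for this image. Then $G_1\times F\to\mathcal G$ is a definable surjective homomorphism with countable kernel.
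\end{proof}

\subsection{The Polish cover}

\begin{proof}[Proof of Theorem \ref{T:main}(2)]
Replace $X$ by $X\times\mathbb N$, with the equivalence relation that ignores the second coordinate. By Lusin--Novikov, every left translation of $\mathcal G$ now has an injective Borel lift. Applying the Schr\"oder--Bernstein construction to such lifts for $g$ and $g^{-1}$, we obtain a Borel automorphism of $X$ lifting left translation by $g$. It preserves null sets.

Let $Z=\{(a,b,c):[a][b]=[c]\}$. Give $Z$ a probability measure $\zeta$ whose null Borel sets are those with $\mu^2$-null projection to the first two coordinates. The three projections $Z\to X$ pull null sets back to null sets. Write $\mathrm{Aut}^*$ for the Polish group of measure class preserving automorphisms, modulo null sets, with the weak topology. It acts continuously on the measure algebra. It follows that
\[H=\{(T,\hat T)\in\mathrm{Aut}^*(X,\mu)\times\mathrm{Aut}^*(Z,\zeta):\hat T(a,b,c)=(Ta,b,Tc)\text{ almost everywhere}\}\]
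is a closed subgroup, hence a Polish group.

Let $(T,\hat T)\in H$. For almost every $(a,b)$ and every $c$ with $[c]=[a][b]$, we have $[Tc]=[Ta][b]$. Fixing a typical $a$ and putting $g_T=[Ta][a]^{-1}$, we get $[Tc]=g_T[c]$ for almost every $c$. This property determines $g_T$. So $(T,\hat T)\mapsto g_T$ is a homomorphism $H\to\mathcal G$ with Borel graph, and it is surjective by the first paragraph.

Its kernel is identified with the full group of $E$, which is Polish in the uniform topology. If the supports of $T_n$ have measure tending to $0$, then so do the supports of $\hat T_n$. So the inclusion of the full group in $H$ is continuous, and the kernel is Polishable. Thus $\mathcal G$ is definably isomorphic to the quotient of $H$ by this kernel. (The inverse is definable too, since the lifts in the first paragraph can be constructed in a Borel way from a representative of $g$.)
\end{proof}

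The following example shows that the subgroup in Theorem \ref{T:main} cannot always be the whole group.

\begin{example}\label{E:index}
Let $\mathbb T=\mathbb R/\mathbb Z$ and $\mathcal H=\mathbb T^{\mathbb Z}/\bigoplus_{\mathbb Z}(\mathbb Z[1/2]/\mathbb Z)$. The shift, and the map that doubles the coordinate of index $0$, induce definable automorphisms of $\mathcal H$. Let $\Delta$ be the countable group they generate. Then $\mathcal G=\mathcal H\rtimes\Delta$ is a measured definable group of countable type.

Suppose that $\mathcal G$ is definably isomorphic to $G/\Gamma$, with $G$ locally compact Polish and $\Gamma$ countable. As in the proof of Theorem \ref{T:main}(1), the inclusion of $\mathcal H$ lifts to a local isomorphism from $\mathbb T^{\mathbb Z}$ to $G$. The $n$th coordinate circle then determines a continuous homomorphism $e_n\colon\mathbb R\to G$. For large $|n|$ this circle lies inside the domain of the local isomorphism, so $\ker e_n=\mathbb Z$. By the uniqueness in Proposition \ref{P:lift}, $e_n$ is conjugate in $G$ to $e_{n+1}$, and $e_0$ is conjugate to $t\mapsto e_0(2t)$. The first fact gives $\ker e_0=\mathbb Z$. The second then gives $\mathbb Z=\frac12\mathbb Z$, a contradiction.
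\end{example}

\section{Hyperfiniteness and definable rings}\label{S:appl}

\begin{proof}[Proof of Corollary \ref{C:main}(1)]
Let $G/\Gamma$ be as in Theorem \ref{T:main}, and let $K$ be the countable set of left cosets of the corresponding subgroup. On $G\times K\times\mathbb N$, let $E'$ relate $(g,k,n)$ to $(g',k',n')$ when $\Gamma g=\Gamma g'$ and $k=k'$. By Lusin--Novikov, there is an injective Borel reduction of $E$ to $E'$ whose range meets every $E'$-class.

The coset relation of a countable normal subgroup of a Polish group is hyperfinite \cite{FS}. Hence $E'$ is hyperfinite, and so is $E$; see \cite[Section 5]{DJK}. The product of Haar measure with counting measure is $E'$-invariant. Its pullback to $X$ is $\sigma$-finite and $E$-invariant, and its null Borel subsets of $\mathcal G$ are invariant under left translations. By Lemma \ref{L:null}, they are the $\mu$-null ones.
\end{proof}

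\begin{proof}[Proof of Corollary \ref{C:main}(2)]
By Theorem \ref{T:main}(3), the additive group is $G/\Gamma$ with $G$ locally compact, Polish and abelian. We show that $\Gamma$ is discrete. Suppose not, so that $\Gamma$ has no isolated points.

Let $b\colon G^2\to G$ be a Borel lift of the multiplication. For $\gamma,\gamma'\in\Gamma$, the function
\[(s,t)\longmapsto b(s+\gamma,t+\gamma')-b(s,t)\]
takes values in $\Gamma$. So there is a $\Gamma^2$-invariant dense $G_\delta$ set $K\subseteq G^2$ on which $b$ is continuous and all these functions are locally constant. Fix $(s,t)\in K$ and put
\[B(u,v)=b(s+u,t+v)-b(s+u,t)-b(s,t+v)+b(s,t).\]
By distributivity, $B$ also lifts the multiplication. It is continuous on the $G_\delta$ set
\[K'=\{(u,v):(s+u,t+v),\ (s+u,t),\ (s,t+v)\in K\},\]
which contains $\Gamma^2$. On $\Gamma^2$, it is locally constant in each variable separately.

Let $Y_0=\{(u,v)\in\Gamma^2:B(u,v)=0\}$, and let $Y$ be its closure in $K'$. Then $Y$ is a nonempty Polish space on which $B$ vanishes. Every point of $Y_0$ is a limit of points of $Y_0$ with a different first coordinate, and also of points with a different second coordinate. Hence, for each $\gamma\in\Gamma$, the closed sets $\{u=\gamma\}$ and $\{v=\gamma\}$ are nowhere dense in $Y$. By the Baire category theorem there is $(u,v)\in Y$ with $u,v\notin\Gamma$. These represent nonzero elements with product zero, a contradiction.

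So $G/\Gamma$ is a locally compact Polish group. Multiplication is Borel and biadditive, hence separately continuous by Pettis' theorem. It therefore has a point of joint continuity \cite[Theorem 8.51]{Kec}, and biadditivity makes it continuous everywhere. If the ring is a field, then inversion is continuous as well, since its multiplicative group has a Polish topology with continuous multiplication \cite[Section 9.C]{Kec}. If it is also uncountable, then it is a nondiscrete locally compact field, that is, a local field.
\end{proof}

\end{document}
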